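\documentclass[a4paper,11pt]{article}
\usepackage[top=2cm,bottom=2cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\mathrm d}
\newcommand{\loc}{\mathrm{loc}}

\title{Hydrodynamic limit of soliton gas for the Korteweg-de Vries and focusing nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive the kinetic equation for dense soliton gas rigorously from the Korteweg-de Vries and the focusing nonlinear Schr\"odinger equations. We first show that the kinetic equation has a unique global solution for every compactly supported admissible initial density of states, soliton condensates included, and that this solution is given by a concave maximisation problem. We then consider multi-soliton solutions with $O(N)$ eigenvalues in a fixed compact subset of the upper half-plane, on space and time scales of order $N$. If the density of states of the Lax operator in spatial windows converges initially, then it converges at other times to the solution of the kinetic equation. For the Korteweg-de Vries equation no further assumption is made. For the nonlinear Schr\"odinger equation the phases of the norming constants are independent and uniform, and the spectrum may fill a two-dimensional region.
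\end{abstract}

\section{Introduction}

\subsection{Soliton gas and its kinetic equation}

Large irregular ensembles of interacting solitons have been studied most thoroughly for the Korteweg-de Vries (KdV) and the focusing nonlinear Schr\"odinger (NLS) equations,
\begin{equation}\label{pde}
u_t+6uu_x+u_{xxx}=0,\qquad i\psi_t+\psi_{xx}+2|\psi|^2\psi=0 .
\end{equation}
A soliton is labelled by a point $\la$ of the upper half-plane $\C^+$. For KdV, $\la=i\eta$ and the free velocity is $s_0=4\eta^2$; for NLS, $s_0=-4\,\mathrm{Re}\,\la$. On large scales $X,T$ the gas is described by its density of states (DOS) $f$, which is expected to obey the kinetic equation
\begin{equation}\label{kin}
f_T+(sf)_X=0,\qquad
s(\la)=s_0(\la)+\frac1{\mathrm{Im}\,\la}\int\ln\left|\frac{\la-\bar\la'}{\la-\la'}\right|[s(\la)-s(\la')]\,f(\rmd\la').
\end{equation}
The rarefied version of \eqref{kin} goes back to Zakharov \cite{Z71}. The dense version was obtained by El \cite{E03} for KdV, and by El and Kamchatnov \cite{EK} and El and Tovbis \cite{ET} for NLS. The theory is reviewed in \cite{E21}. Its derivations are formal: they start from a collision rate assumption or from the Whitham modulation equations. Two questions therefore arise. Is the Cauchy problem for \eqref{kin} well posed, and does its solution describe solutions of \eqref{pde}?

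\subsection{Rigorous theory}

Finite-component reductions of \eqref{kin} are integrable \cite{EKPZ}, and for KdV condensates \eqref{kin} reduces to the Whitham equations \cite{CERT}. Kuijlaars and Tovbis \cite{KT} solved the stationary dispersion relations by minimising a Green energy. H\"ubner and Doyon \cite{HD} proved global existence and uniqueness for the equations of generalised hydrodynamics under a bound on the occupation function which, as they note, excludes most soliton gases.

On the side of the wave equations, the zero dispersion limit of Lax and Levermore \cite{LL} and the Riemann-Hilbert analyses in \cite{GGJM,GGJMM} concern special coherent families. Random NLS multi-solitons were treated in \cite{GGMN} for bounded $x,t$, and a random Toda condensate in \cite{MP} on logarithmic scales. Euler-scale limits are known for hard rods \cite{BDS} and the box-ball system \cite{CS}, and have very recently been established for the Toda lattice by Aggarwal and Nicoletti \cite{AN}. The work closest to ours is that of Doyon \cite{D26}. He defines positions of KdV solitons and proves, under conditions on their spectrum and density, that they describe the weak limits of the conserved densities. The propagation of these conditions in time and the proof of \eqref{kin} are left open there. We know of no proof of \eqref{kin} for a general dense gas of either equation \eqref{pde}.

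Here we answer both questions for both equations, with no restriction on the density. Several ingredients are borrowed. The replacement of a tau function by its largest term, and the resulting quadratic variational problem, are due to Lax and Levermore \cite{LL}. Height functions and free coordinates come from \cite{DSY,HD}. Green potentials, and the use of positive superharmonic functions to control the flux, appear in \cite{KT}. Random-phase multi-solitons were used as a model of NLS turbulence in \cite{Gel}. Our NLS resolvent bound is a fractional moment estimate in the spirit of \cite{AM}.

The results are stated in Section~\ref{sec:results}. The kinetic equation is solved in Section~\ref{sec:kinetic} and derived in Section~\ref{sec:limit}. Section~\ref{sec:outlook} discusses the scope of the results.

\section{Kinetic equation and multi-soliton ensembles}\label{sec:results}

Fix a compact set $\Gamma$ in the open half-disc $H=\{z\in\C^+:|z|<r\}$, with $\Gamma\subset i\R^+$ for KdV. Put
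\[
b(z)=\mathrm{Im}\,z,\quad g(z,w)=\ln\left|\frac{z-\bar w}{z-w}\right|,\quad G\mu(z)=\int g(z,w)\,\mu(\rmd w),\quad \langle\mu,\mu'\rangle=\int G\mu\,\rmd\mu',
\]
and $\|\mu\|^2=\langle\mu,\mu\rangle$. The two equations differ in the phase $\theta$ and the speed $c$:
\[
\text{KdV: }\ \theta(z;x,t)=zx+4z^3t,\ \ c=36r^2;\qquad \text{NLS: }\ \theta(z;x,t)=zx+2z^2t,\ \ c=8r .
\]
For $P=(X,T)$ let $\beta_P(z)=\mathrm{Im}\,\theta(z;X,T)$. It is linear in $P$ and equals $b\,(X-s_0T)$ on $\Gamma$.

\subsection{Cauchy problem for the kinetic equation}

A positive measure $f$ on $\Gamma$ is \emph{admissible} if $Gf\le b$ in $\C^+$. This corresponds to the constraint $\sigma\ge0$ of \cite{ET,E21}, with equality on the support of $f$ for a condensate. An \emph{admissible profile} is a measurable family $f^0_X$ of admissible measures vanishing for large $|X|$. With $v=sf$, the equation of state in \eqref{kin} reads
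\begin{equation}\label{eos}
s\,(b-Gf)=bs_0-Gv .
\end{equation}

A \emph{solution} of \eqref{kin} is a measurable family of admissible measures $f_P$, $P\in\R^2$, vanishing for $|X|>L(1+|T|)$ with some $L$, together with a bounded Borel function $s(\la,P)$. We require that $f_T+v_X=0$ in distributions, and that \eqref{eos} holds $f_P$-a.e.\ for a.e.\ $P$.

Admissible measures have uniformly bounded mass, as one sees by evaluating $Gf$ at $2ir$. The transport equation therefore amounts to the existence of a \emph{height function} $h_P$: a measure on $\Gamma$, Lipschitz in $P$ in total variation, vanishing for large $X$, with $\partial_Xh=-f$ and $\partial_Th=v$. This defines $f$ at every time, and the initial condition is
\[
h_{(X,0)}=h^0_X:=\int_X^\infty f^0_{X'}\,\rmd X' .
\]
Let $Y^0_X=X+Gh^0_X/b$. Let $\rho$ be the image of the measure $f^0_X(\rmd\la)\,\rmd X$ under the map $(\la,X)\mapsto(\la,y)=(\la,Y^0_X(\la))$.

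\begin{theorem}\label{th1}
For every admissible profile $f^0$ the kinetic equation has a solution, and $f$ and $sf$ are unique. It satisfies $|s|\le c$. Its height function $h_P$ is the $\la$-marginal of any maximiser in
\begin{equation}\label{var}
\Phi(P)=\max_{0\le\nu\le\rho}J_P(\nu),\qquad J_P(\nu)=\int(by-\beta_P)\,\rmd\nu-\tfrac12\|h\|^2,
\end{equation}
where $h$ denotes the $\la$-marginal of $\nu$.
\end{theorem}

The Lax-Levermore problem corresponds to the case where $\rho$ is carried by a graph $y=y(\la)$.

\subsection{Windowed density of states}

For each $N$ take $n\le C_0N$ distinct points $\la_j\in\Gamma$ and arbitrary real numbers $y_j$. Write $b_j=b(\la_j)$, $g_{jk}=g(\la_j,\la_k)$ and $(x,t)=NP$. For $S\subset\{1,\dots,n\}$ define
\begin{gather}
W_P(S)=\frac1N\sum_{j\in S}\big(b_jy_j-\beta_P(\la_j)\big)-\frac1{2N^2}\sum_{j,k\in S,\ j\ne k}g_{jk},\qquad B_S(z)=\prod_{j\in S}\frac{z-\la_j}{z-\bar\la_j},\nonumber\\
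\gamma_j(P)=\exp\big(2Nb_jy_j+i\phi_j+2i\theta(\la_j;x,t)\big)\prod_{k\ne j}\frac{\la_j-\la_k}{\la_j-\bar\la_k},\label{gamma}
\end{gather}
and let $B=B_{\{1,\dots,n\}}$.

\medskip
{\it KdV equation.} We set $\phi_j=\pi$. The general $n$-soliton solution is \cite{GGKM,NMPZ}
\begin{equation}\label{taukdv}
u_N=2\partial_x^2\ln\tau,\qquad \tau=\sum_S e^{2N^2W_P(S)} .
\end{equation}

{\it NLS equation.} We take $\phi_1,\dots,\phi_n$ independent and uniform on $[0,2\pi)$, and put $p_j=(1,\gamma_j)^{\top}$. Let $M(z)$ be the rational $2\times2$ matrix with simple poles at the $\bar\la_j$ such that $M(\infty)=I$, $M(\bar z)^*M(z)=I$, $\det M=B$ and $M(\la_j)p_j=0$. Then $\psi_N=2i\lim_{z\to\infty}zM_{12}$ is the $n$-soliton solution, and $\Psi=Me^{-i\theta\sigma_3}$ solves the Lax pair, whose spatial part is \cite{ZS,NMPZ}
\begin{equation}\label{zs}
\Psi_x=\begin{pmatrix}-iz&\psi_N\\-\bar\psi_N&iz\end{pmatrix}\Psi .
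\end{equation}

Following the windowing idea of \cite{E21}, we read the DOS from the wave field. At time $NT$, restrict the Lax problem to the interval $[NX_1,NX_2]$. For KdV this is $-\varphi''-u_N\varphi=z^2\varphi$ with Dirichlet conditions. For NLS it is \eqref{zs} for a column vector, with $\Psi_1=e^{i\alpha_k}\Psi_2$ at $NX_k$, where $\alpha_1,\alpha_2$ are further independent uniform phases. Define
\[
\mathcal N^N(X_1,X_2;T)=\frac1N\sum_{\text{eigenvalues }z\in\C^+}\delta_z ,
\]
counting algebraic multiplicities. Convergence of these measures is tested on $C_c(\C^+)$. Probabilistic qualifiers below concern NLS only.

\begin{theorem}\label{th2}
Suppose that $\mathcal N^N(X_1,X_2;0)$ converges in probability whenever $X_-\le X_1<X_2\le X_+$. Let $\triangle=\{P:X_-+c|T|\le X\le X_+-c|T|\}$.
\begin{enumerate}
\item[(i)] The limits are $\int_{X_1}^{X_2}f^0_X\,\rmd X$ for a non-random admissible profile $f^0$ supported in $[X_-,X_+]$.
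\item[(ii)] Let $f$ be the solution of \eqref{kin} with initial profile $f^0$. If $(X_1,T),(X_2,T)\in\triangle$ and $X_1<X_2$, then almost surely
\[
\mathcal N^N(X_1,X_2;T)\to\int_{X_1}^{X_2}f_{(X,T)}\,\rmd X .
\]
\item[(iii)] For each $T$, almost surely and as distributions in $X$ inside $\triangle$, the fields evaluated at $(NX,NT)$ satisfy
\[
u_N\to4\int\eta\,\rmd f,\qquad u_N^2\to\frac{16}3\int\eta^3\,\rmd f,\qquad |\psi_N|^2\to4\int\mathrm{Im}\,\la\,\rmd f .
\]
\end{enumerate}
Moreover, every admissible profile arises from a sequence that satisfies the hypothesis on all intervals.
\end{theorem}

No assumption is made on the spacing of the eigenvalues, the size of the norming constants, or the field outside $[X_-,X_+]$. The hypothesis only selects the initial data: by Lemma~\ref{window} below and a diagonal argument, every sequence has a subsequence that satisfies it.

\section{Global solution of the kinetic equation}\label{sec:kinetic}

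\subsection{Green potentials}

We use three standard facts \cite{ST,AG,Hor}.
\begin{enumerate}
\item[(P1)] $\Delta G\mu=-2\pi\mu$, and $\langle\cdot,\cdot\rangle$ is an inner product on differences of positive measures of finite energy. For positive measures on $\Gamma$, both $G\mu(z)$ and $\langle\mu,\mu'\rangle$ are weakly lower semicontinuous. Weak convergence implies convergence of the potentials in $L^1_\loc$.
\item[(P2)] (Domination.) Let $\mu\ge0$ have bounded potential and let $U\ge0$ be superharmonic in $\C^+$. If $G\mu\le U$ holds $\mu$-a.e., it holds everywhere.
\item[(P3)] A sequence of subharmonic functions on a domain, locally uniformly bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_\loc$.
\end{enumerate}

Let $\mathcal K=\{e=(\xi,\zeta):\xi\ge c|\zeta|\}$. For $e\in\mathcal K$ the radial derivative of $\beta_e$ on $|z|=r$ is non-negative, because $|\sin k\vartheta|\le k\sin\vartheta$ on $[0,\pi]$. Continue $\beta_e$ outside $H$ as $\beta_e(r^2/\bar z)$. The result is continuous, is harmonic off the semicircle, and vanishes on $\R$ and at infinity. It is therefore the potential of the positive measure $\sigma_e=\pi^{-1}\partial_{|z|}\beta_e\,|\rmd z|$ on the semicircle:
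\begin{equation}\label{sigma}
G\sigma_e=\beta_e\ \text{ in }H,\qquad G\sigma_e\le C\xi,\qquad G\sigma_{(\xi,0)}\le\xi b\ \text{ in }\C^+ .
\end{equation}

We say that positive measures $\mu_\eps$ on $\Gamma$ converge \emph{strongly} to $\mu$ if they converge weakly and $\limsup\|\mu_\eps\|\le\|\mu\|<\infty$.

\begin{lemma}\label{strong}
If $\mu_\eps\to\mu$ and $\mu'_\eps\to\mu'$ strongly, then $G\mu_\eps\to G\mu$ in $L^1(\mu')$, and $\int\chi\,G\mu_\eps\,\rmd\mu'_\eps\to\int\chi\,G\mu\,\rmd\mu'$ for all $\chi\in C(\Gamma)$.
\end{lemma}

\begin{proof}
Since $\liminf\langle\mu_\eps,\mu\rangle\ge\|\mu\|^2$, we have $\|\mu_\eps-\mu\|\to0$, and likewise for $\mu'$. So the mutual energies converge. Together with $\liminf G\mu_\eps\ge G\mu$, this gives the first claim by Scheff\'e's argument. For the second, take $0\le\chi\le1$ and apply lower semicontinuity to both kernels $\chi g$ and $(1-\chi)g$.
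\end{proof}

Let $\mu_P\ge0$ be a measurable family with bounded mass and energy. Its mollifications in $P$, and its averages over short segments in a fixed direction, converge strongly to $\mu_P$ for a.e.\ $P$. This follows from Minkowski's inequality and Lebesgue's differentiation theorem, applied to $\|\mu_P\|$ and to countably many test functions.

\subsection{Variational problem and comparison principle}

The measure $\rho$ has compact support, and its marginal $m=\int f^0_X\,\rmd X$ has bounded potential. The functional $J_P$ is upper semicontinuous on a weakly compact convex set, so a maximiser exists. Let $\nu_P$ be any competitor, with marginal $h_P$, and put $Y_P=(\beta_P+Gh_P)/b$. Then
\begin{equation}\label{expand}
J_P(\nu)=J_P(\nu_P)+\int b\,(y-Y_P)\,\rmd(\nu-\nu_P)-\tfrac12\|h-h_P\|^2 .
\end{equation}
Hence $\nu_P$ is a maximiser if and only if
\begin{equation}\label{EL}
\mathbf 1_{\{y>Y_P(\la)\}}\,\rho\le\nu_P\le\mathbf 1_{\{y\ge Y_P(\la)\}}\,\rho ,
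\end{equation}
and all maximisers have the same marginal. From now on $h_P$ denotes this marginal.

Admissibility makes $Y^0_X$ non-decreasing in $X$. So the image of $\mathbf 1_{\{X'>X\}}f^0_{X'}\,\rmd X'$ satisfies \eqref{EL} at $P=(X,0)$, and $h_{(X,0)}=h^0_X$. Also, \eqref{EL} gives $h_P=0$ for $X>L(1+|T|)$ and $h_P=m$ for $X<-L(1+|T|)$, with a suitable $L$. Finally, $\nu_{P'}\le\nu_P$ where $Y_{P'}>Y_P$, and vice versa. This yields the inequality between measures
\begin{equation}\label{mono}
(\beta_{P'-P}-G\mu)\,\mu\ge0,\qquad \mu=h_P-h_{P'},\quad P,P'\in\R^2 .
\end{equation}

\begin{lemma}\label{compare}
If $e=P'-P\in\mathcal K$, then $\mu=h_P-h_{P'}$ satisfies $\mu\ge0$ and $G\mu\le G\sigma_e$.
\end{lemma}

\begin{proof}
By \eqref{mono} and \eqref{sigma}, $G\mu^+\le G\sigma_e+G\mu^-$ holds $\mu^+$-a.e., hence everywhere by (P2). In particular $Y_{P'}\ge Y_P$. If $\rho$ gives no mass to any graph $y=Y(\la)$, then \eqref{EL} gives $\mu\ge0$.

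In general, replace $y$ by $y+\delta U$, where $U$ is independent and uniform on $[0,1]$. The new measure charges no graph, and the argument just given applies to its heights $h^\delta_P$. Every competitor in either problem has a counterpart in the other with the same marginal and a value differing by $O(\delta)$. So \eqref{expand} gives $\|h^\delta_P-h_P\|^2=O(\delta)$. Smooth test functions are potentials, so $h^\delta_P\to h_P$ weakly, and $\mu\ge0$ follows.
\end{proof}

\subsection{Existence}

Every vector is a difference of two vectors of $\mathcal K$ of comparable length. By Lemma~\ref{compare}, $h_P$ is thus Lipschitz in total variation. Its weak derivatives $f=-\partial_Xh$ and $v=\partial_Th$ exist a.e., and they satisfy $cf\pm v\ge0$ and $Gf\le b$. Hence $v=sf$ with $|s|\le c$, and only \eqref{eos} remains to be proved.

For a.e.\ $P$ and every rational $e=(\xi,\zeta)\in\mathcal K$, the quotient $(h_P-h_{P+\eps e})/\eps$ is an average of $\xi f-\zeta v$ over a segment, and it converges strongly. Apply \eqref{mono} to the points $P+\eps e'$ and $P+\eps e$, divide by $\eps^2$, and use Lemma~\ref{strong}. Writing now $(\xi,\zeta)=e-e'$, which is an arbitrary rational vector, we obtain
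\[
(\xi-\zeta s)\,\big[\xi(b-Gf)-\zeta(bs_0-Gv)\big]\ge0\qquad f_P\text{-a.e.}
\]
By continuity this holds for all real $\xi,\zeta$. Taking $\zeta=1$ and letting $\xi\to s$ from both sides gives \eqref{eos}.

\subsection{Uniqueness}

Let $(f,s)$ be any solution, with $|s|\le c'$ and height $\tilde h$. Put $Y=(\beta_P+G\tilde h_P)/b$, and let a superscript $\eps$ denote mollification in $P$ with an even non-negative kernel.

If $\xi\ge c'|\zeta|$, the measure $\tilde h^\eps_P-\tilde h^\eps_{P+e}$ is positive, with potential at most $(\xi+c'|\zeta|)b$. By (P1) the same holds without mollification. So $Y$ is Lipschitz in $P$, uniformly in $\la\in\Gamma$, and is non-decreasing in $X$.

Let $F_T=f_{(X,T)}(\rmd\la)\,\rmd X$. The transport equation gives
\[
\int\varphi\,\rmd F_{T_2}-\int\varphi\,\rmd F_{T_1}=\int_{T_1}^{T_2}\!\!\int(\varphi_T+s\varphi_X)\,\rmd F_T\,\rmd T
\]
for products of a continuous function of $\la$ and a smooth function of $P$. A monotone class argument extends this to bounded Borel functions of $\la$. Fourier expansion in $P$ then extends it to $\varphi=\chi(\la)\kappa(Y^\eps)$, with $\chi$ continuous and $\kappa$ smooth. For this $\varphi$, equation \eqref{eos} gives
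\[
\varphi_T+s\varphi_X=\frac{\chi\,\kappa'(Y^\eps)}{b}\big[G(v^\eps-v)-s\,G(f^\eps-f)\big].
\]
The right side is uniformly bounded. For a.e.\ $P$ it tends to zero in $L^1(f_P)$, by Lemma~\ref{strong} applied to $f$ and $c'f+v$.

Thus the image of $F_T$ under $(\la,X)\mapsto(\la,Y)$ does not depend on $T$, and so equals $\rho$. Since $Y$ is non-decreasing in $X$, the image of $\mathbf 1_{\{X'>X\}}F_T$ satisfies \eqref{EL} with marginal $\tilde h_P$. Hence $\tilde h_P=h_P$, and Theorem~\ref{th1} is proved. \qed

\medskip
We shall also need the fact that \eqref{mono}, tested only against the initial line, determines $h_P$.

\begin{lemma}\label{char}
Let $f^0$ be supported in $[X_-,X_+]$ and let $0\le h\le m$. Suppose that $(\beta_{(X,0)-P}-G\mu)\mu\ge0$ for $\mu=h-h^0_X$ and every $X\in[X_-,X_+]$. Then $h=h_P$.
\end{lemma}

\begin{proof}
With $Y=(\beta_P+Gh)/b$, the assumption reads $(Y^0_X-Y)(h-h^0_X)\ge0$. Write $f^0_X(\rmd\la)\rmd X=m(\rmd\la)F_\la(\rmd X)$ and $h=km$. For $m$-a.e.\ $\la$ and all $X$ in a countable dense set containing $X_\pm$, we have $F_\la(\{X\})=0$ and
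\[
Y^0_X>Y\ \Rightarrow\ k\ge F_\la([X,X_+]),\qquad Y^0_X<Y\ \Rightarrow\ k\le F_\la([X,X_+]).
\]
Since $Y^0_X$ is continuous and non-decreasing in $X$, it follows that $F_\la(Y^0>Y)\le k\le F_\la(Y^0\ge Y)$. So $h$ is the marginal of a measure that satisfies \eqref{EL}.
\end{proof}

\section{Thermodynamic limit of multi-soliton solutions}\label{sec:limit}

The plan is as follows. A set $S$ that nearly maximises $W_P$ plays the role of the solitons lying to the right of $P$. We show that it controls the growth of the Jost solutions, and hence the spectra of windows. An exchange argument then gives \eqref{mono} in the limit, and Lemma~\ref{char} identifies the limit.

\subsection{Tau functions and Jost solutions}

{\it KdV equation.} Put $w_S=e^{2N^2W_P(S)}/\tau$, and
\[
a_+=\sum_Sw_SB_S,\qquad a_-=\sum_Sw_SB_{S^c}.
\]
Then $e^{\pm izx}a_\pm$ are the Jost solutions decaying at $\pm\infty$, and their Wronskian is $2izB$ \cite{GGKM,NMPZ}.

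\medskip
{\it NLS equation.} Let $a_-,a_+$ be the first and second columns of $M$. Put $K(w,z)=i/(z-\bar w)$. The tau function
\[
\tau=\det\big[K(\la_k,\la_j)\,p_k^*p_j\big],\qquad |\psi_N|^2=\partial_x^2\ln\tau
\]
(see \cite{ZS}), is the Gram determinant of the functions $p_je^{i\la_j\xi}$ in $L^2(\R^+;\C^2)$. It is thus the squared norm of their wedge product, which is affine in each $e^{i\phi_j}$.

By Cauchy's formula, the principal minors of $[K(\la_k,\la_j)]$ are
\[
\mathcal C(S)=\prod_{j\in S}(2b_j)^{-1}\exp\Big(-\sum_{j,k\in S,\ j\ne k}g_{jk}\Big).
\]
Expanding the wedge product and using \eqref{gamma}, we get
\begin{equation}\label{mean}
\E\tau=\sum_S\mathcal C(S)\,\mathcal C(S^c)\prod_{j\in S}|\gamma_j|^2=\mathcal C(\{1,\dots,n\})\sum_Se^{4N^2W_P(S)} .
\end{equation}

The matrix $M$ is built by adding the solitons one at a time, in any order \cite{NMPZ}. If $M^{(j)}$ is the matrix formed from all $(\la_k,p_k)$ with $k\ne j$, then
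\begin{equation}\label{dress}
M=E_jM^{(j)},\qquad E_j(z)=I-\Pi_j+\frac{z-\la_j}{z-\bar\la_j}\,\Pi_j ,
\end{equation}
where $\Pi_j$ is the orthogonal projection onto $M^{(j)}(\la_j)p_j$. A direct computation gives
\[
K(w,z)E_j(w)^*E_j(z)=K(w,z)I-\frac{K(w,\la_j)K(\la_j,z)}{K(\la_j,\la_j)}\,\Pi_j .
\]
So one step of Gaussian elimination in a Gram determinant multiplies the remaining vectors by an elementary factor. Adjoin test points $Z=(z_1,\dots,z_\ell)$, each with the vector $(0,1)^\top$, and call the enlarged determinant $\tau^Z$. Eliminating the $n$ original indices and using Hadamard's inequality, we find
\begin{equation}\label{had}
\frac{\tau^Z}{\tau}\le\prod_{l=1}^\ell\frac{|a_+(z_l)|^2}{2b(z_l)} .
\end{equation}
With the vector $(1,0)^\top$ the same holds for $a_-$.

For both equations $a_\pm$ are analytic in $\C^+$, $|a_\pm|\le1$ on its closure, and
\begin{equation}\label{prop}
a_-(\la_j)=-\gamma_j\,a_+(\la_j),\qquad |\gamma_j(P)/\gamma_j(P')|=e^{2N\beta_{P'-P}(\la_j)} .
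\end{equation}

\subsection{Random phases and the resolvent}

\begin{lemma}\label{phase}
Let $F\not\equiv0$ be a Hilbert space valued function of $n$ independent uniform phases, affine in each $e^{i\phi_j}$. Then
\[
\E|F|^{-1/2}\le2^n(\E|F|^2)^{-1/4}.
\]
If $F=F_N$ also depends on a parameter with probability distribution $\omega_N$, then almost surely
\[
\int\big|\ln|F|^2-\ln\E|F|^2\big|\,\rmd\omega_N=O(n+\ln N).
\]
\end{lemma}

\begin{proof}
For a suitable $\phi_0$,
\[
|A+e^{i\phi}A'|^2\ge(|A|^2+|A'|^2)\cos^2\tfrac12(\phi-\phi_0),
\]
and the mean of $|\cos|^{-1/2}$ is at most $2$. Averaging over one phase therefore costs a factor $2$ and replaces $F=A+e^{i\phi}A'$ by the pair $(A,A')$. This pair is affine in the remaining phases and has the same mean square. Induction gives the first claim.

Hence $L=\ln(|F|^2/\E|F|^2)$ satisfies $\E e^{|L|/4}\le2^{n+1}$. The inequalities of Jensen and Markov and the Borel-Cantelli lemma give the second claim.
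\end{proof}

\begin{lemma}\label{res}
Fix $P,P'$, and let $V=V_N$ be finite Blaschke products in $\C^+$. Almost surely, for large $N$ and all $z\in\C^+$,
\[
\frac{|V|\,|a_+(P')|\,|a_-(P)|}{|B|}(z)\le1+CN^6\max_\Gamma|Ve^{N\beta_{P'-P}}|\sum_j\Big(1+\frac1{|z-\la_j|}\Big).
\]
\end{lemma}

\begin{proof}
Let $q_j(P)=|a_+||a_-|/|B'|$, evaluated at $\la_j$. We claim that $\max_jq_j\le N^6$ for large $N$.

For KdV, $q_j$ is the square of the $j$-th normalised eigenfunction, and $u_N=4\sum b_jq_j$ \cite{GGKM}. By \eqref{taukdv}, $u_N$ is $8$ times the variance of $\sum_{j\in S}b_j$ under the weights $w_S$. So $u_N\le2r^2n^2$, and the claim follows.

For NLS, let $A_-,A_+$ be the columns of $M^{(j)}(\la_j)$; they do not depend on $\phi_j$. By \eqref{dress}, at $\la_j$,
\[
|a_-|\le|A_-|,\qquad |a_+|=\frac{|\det M^{(j)}|}{|A_-+\gamma_jA_+|},\qquad |B'|=\frac{|\det M^{(j)}|}{2b_j}.
\]
Thus $q_j\le2b_j|A_-|/|A_-+\gamma_jA_+|$, and Lemma~\ref{phase} with one phase gives $\E q_j^{1/2}\le C$. The probability that $\max q_j>N^6$ is then $O(N^{-2})$, which proves the claim.

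The rational function $R=Va_+(P')a_-(P)^\top/B$ is bounded at infinity and has norm at most $1$ on $\R$. By \eqref{prop}, its residue $R_j$ at $\la_j$ has norm $|Ve^{N\beta_{P'-P}}|(\la_j)\sqrt{q_j(P)q_j(P')}$. It remains to apply the maximum principle to $R-\sum_jR_j/(z-\la_j)$.
\end{proof}

\subsection{Growth of the Jost solutions}

Put $m^N=N^{-1}\sum_j\delta_{\la_j}$.

\begin{lemma}\label{jost}
For every $P$ there are non-random sets $S_P$ with $W_P(S_P)\ge\max W_P-O(1/N)$ and the following property. With $h^N_P=N^{-1}\sum_{j\in S_P}\delta_{\la_j}$, almost surely
\[
U_+:=N^{-1}\ln|a_+|+Gh^N_P\to0,\qquad U_-:=N^{-1}\ln|a_-|+G(m^N-h^N_P)\to0
\]
in $L^1_\loc(\C^+)$.
\end{lemma}

\begin{proof}
{\it (i) KdV.} At $z=i\varkappa$ with $\varkappa>r$, all $B_S$ are positive. Draw $S$ at random with the weights $w_S$. Each of the events
\[
w_S<2^{-n}N^{-2},\qquad B_S>N^2a_+,\qquad B_{S^c}>N^2a_-
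\]
has probability at most $N^{-2}$. By the Borel-Cantelli lemma we can fix sets $S_P$ that, for each rational $\varkappa>r$, avoid all three for large $N$. Avoiding the first gives the bound on $W_P(S_P)$. Further, $B_SB_{S^c}=B$, and $a_+a_-\le N^CB$ by Lemma~\ref{res} with $V=1$ and $P'=P$. Hence $U_\pm(i\varkappa)=O(N^{-1}\ln N)$.

A zero of $a_\pm$ in $\C^+$ gives a Dirichlet eigenvalue $z^2$ of a self-adjoint operator on a half-line. All such zeros therefore lie on the slit $i(0,r]$. The functions $N^{-1}\ln|a_\pm|$ are thus non-positive, subharmonic, harmonic off the slit, and even in $\mathrm{Re}\,z$.

By (P1) and (P3), every subsequence of $U_\pm$ has a further subsequence converging in $L^1_\loc$, and locally uniformly off the slit. The limit is harmonic there, and it vanishes together with its normal derivative on the ray $i(r,\infty)$. So it is zero a.e.

{\it (ii) NLS.} Let $S=S_P$ be an exact maximiser of $W_P$. Let $\omega$ be the uniform probability measure on a closed disc in $\C^+$ with rational centre and radius, and let $\ell=\lceil\sqrt N\rceil$. In the expansion of $\E\tau^Z$ analogous to \eqref{mean}, keep only the term $S$. This gives
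\[
\frac{\E\tau^Z}{\E\tau}\ge2^{-n}\frac{\mathcal C(S\cup Z)}{\mathcal C(S)}
=2^{-n}\prod_l\frac{e^{-2NGh^N_P(z_l)}}{2b(z_l)}\,\exp\Big(-\sum_{l\ne l'}g(z_l,z_{l'})\Big).
\]
Take logarithms and integrate over $Z$ with respect to $\omega^{\otimes\ell}$. By Lemma~\ref{phase}, replacing $\E\tau^Z$ and $\E\tau$ by $\tau^Z$ and $\tau$ almost surely costs only $O(N)$. Comparison with \eqref{had} gives
\[
2\ell N\int U_+\,\rmd\omega\ge-O(N)-\ell^2\|\omega\|^2,\qquad\text{so}\qquad\int U_+\,\rmd\omega\ge-O(N^{-1/2}).
\]
The test vector $(1,0)^\top$ gives the same bound for $U_-$.

On the other hand, $U_++U_-=N^{-1}\ln(|a_+||a_-|/|B|)$. By Lemma~\ref{res} and Jensen's inequality, its integral against $\omega$ is at most $O(N^{-1}\ln N)$. Hence $\int U_\pm\,\rmd\omega\to0$ almost surely, for all rational discs at once. By (P1) and (P3), $U_\pm$ is then precompact in $L^1_\loc$, and every limit point vanishes.
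\end{proof}

\subsection{Spectrum of a window}

The next lemma contains a non-stationary version of the Thouless formula, which relates the Lyapunov exponent to the DOS (cf.\ \cite{JM}).

\begin{lemma}\label{window}
Let $0\ne e=P'-P\in\mathcal K$. Every weak limit point $\mu$ of $h^N_P-h^N_{P'}$ satisfies $\mu\ge0$ and $G\mu\le G\sigma_e$. If $P=(X_1,T)$ and $P'=(X_2,T)$, then almost surely
\[
\mathcal N^N(X_1,X_2;T)-(h^N_P-h^N_{P'})\to0 .
\]
\end{lemma}

\begin{proof}
Choose Blaschke products $V_N$ with zeros on the semicircle whose counting measures, divided by $N$, converge weakly to $\sigma_e$. Then $N^{-1}\ln|V_N|\to-G\sigma_e$ in $L^1_\loc$ and uniformly on $\Gamma$. By \eqref{sigma}, $\max_\Gamma|V_Ne^{N\beta_e}|=e^{o(N)}$.

Pass to a subsequence along which $h^N_P-h^N_{P'}\to\mu$; the null sets used below do not depend on this choice. Lemmas~\ref{res} and~\ref{jost} give $G\mu\le G\sigma_e$ a.e. Therefore
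\[
\Lambda:=\beta_e-G\mu\ge0\quad\text{a.e. in }\Omega,
\]
where $\Omega=\C^+$ if $P,P'$ have the same time and $\Omega=H$ otherwise. Put $\Theta=N\theta(z;e)$ and
\[
t_\pm=e^{\pm N\beta_e}\,|a_\mp(P')|\,|a_\pm(P)|/|B| .
\]
By Lemma~\ref{jost}, $N^{-1}\ln t_\pm\to\pm\Lambda$ in $L^1_\loc$. We now construct an analytic function $\mathcal D$ with $N^{-1}\ln|\mathcal D|\to\Lambda$ in $L^1_\loc(\Omega)$.

{\it (i) KdV.} Take
\[
\mathcal D=\big[e^{-i\Theta}a_-(P')a_+(P)-e^{i\Theta}a_+(P')a_-(P)\big]/B .
\]
Its poles cancel by \eqref{gamma} and \eqref{prop}, and its two terms have moduli $t_+$ and $t_-$. The function $\Lambda$ is harmonic and non-negative on the connected set $\Omega\setminus\Gamma$, and $\Gamma$ has zero area. If $\Lambda$ vanished identically there, its Laplacian would give $\mu=0$, and then $\beta_e=0$, which is false. So $\Lambda>0$ a.e.

Hence $N^{-1}\ln|\mathcal D|\to\Lambda$ locally in measure. These functions are subharmonic, and the bound $|\mathcal D|\le t_++t_-$ with the sub-mean value inequality makes them locally uniformly bounded above. By (P3) they converge in $L^1_\loc(\Omega)$.

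{\it (ii) NLS.} The transfer matrix $\mathcal T=M(P')e^{-i\Theta\sigma_3}M(P)^{-1}$ of the Lax pair is entire in $z$ and has determinant $1$. It is the sum of two rank-one matrices of norms $t_+$ and $t_-$. Thus
\[
\max(1,t_+-t_-)\le\|\mathcal T\|\le t_++t_- ,
\]
which gives $\ln t_+-\ln^+t_--\ln2\le\ln\|\mathcal T\|\le\ln2+\max\ln t_\pm$. Since $\Lambda\ge0$, we get $N^{-1}\ln\|\mathcal T\|\to\Lambda$ in $L^1_\loc(\Omega)$. Take
\[
\mathcal D=(1,-e^{i\alpha_2})\,\mathcal T\,(e^{i\alpha_1},1)^\top .
\]
The mean of $|\mathcal D|^2$ over $\alpha_1,\alpha_2$ is the squared Hilbert-Schmidt norm of $\mathcal T$. Lemma~\ref{phase}, with these two phases and the parameter $z$, shows that $N^{-1}\ln|\mathcal D|$ has the same limit.

In both cases, taking Laplacians shows that the counting measure of the zeros of $\mathcal D$, divided by $N$, converges in $\Omega$ to $(2\pi)^{-1}\Delta\Lambda=\mu$. So $\mu\ge0$, and $G\mu\le G\sigma_e$ holds everywhere by lower semicontinuity. At equal times $\mathcal D$ is the characteristic function of the window problem (up to a factor $\pm2iz$ for KdV). The last claim follows, since every subsequence has a further subsequence of the kind considered.
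\end{proof}

\subsection{Exchange of solitons}

\begin{lemma}\label{exchange}
Let $P,P'$ be arbitrary. Suppose that $\mu^N=h^N_P-h^N_{P'}\to\mu$ along a subsequence, and that $|\mu|$ has finite energy. Then $(\beta_{P'-P}-G\mu)\mu\ge0$.
\end{lemma}

\begin{proof}
Given a set $I\subset\C$, exchange between $S_P$ and $S_{P'}$ the parts whose eigenvalues lie in $I$. This cannot increase $W_P(S_P)+W_{P'}(S_{P'})$ by more than $O(1/N)$. In the difference, the terms with $y_j$ cancel, and so do the interactions within $I$ and within its complement. What remains is
\[
\iint_{I\times I^c}g\,\rmd\mu^N\rmd\mu^N\le\int_I\beta_{P'-P}\,\rmd\mu^N+O(1/N),
\]
uniformly in $I$.

Let $I$ be the disc $D(w,\delta)$, and integrate over $w$ with the weight $\chi(w)/\pi\delta^2$, where $0\le\chi\in C_c(\C)$. The kernel on the left becomes $g\,\chi_\delta$, with
\[
\chi_\delta(\la,\la')=\frac1{\pi\delta^2}\int_{D(\la,\delta)\setminus D(\la',\delta)}\chi(w)\,\rmd^2w\le C\min\Big(1,\frac{|\la-\la'|}\delta\Big).
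\]
So $g\chi_\delta$, set equal to zero on the diagonal, is continuous, and we may let $N\to\infty$. As $\delta\to0$, $\chi_\delta(\la,\la')\to\chi(\la)$ off the diagonal. The diagonal is a null set because $|\mu|$ has finite energy, and dominated convergence gives $\int\chi\,G\mu\,\rmd\mu\le\int\chi\,\beta_{P'-P}\,\rmd\mu$.
\end{proof}

The cancellation inside $I$ is the reason why arbitrarily close eigenvalues cause no difficulty.

\subsection{Proof of Theorem~\ref{th2}}

{\it (i) Initial profile.} Let $P_\pm=(X_\pm,0)$. By the hypothesis and Lemma~\ref{window}, the non-random measures $h^N_{(X,0)}-h^N_{P_+}$ converge for each $X\in[X_-,X_+]$. Call the limit $h^0_X$. By the same lemma and \eqref{sigma}, for $X_1<X_2$ the difference $h^0_{X_1}-h^0_{X_2}$ is positive, with potential at most $(X_2-X_1)b$. So $h^0_X$ is Lipschitz in total variation, and $f^0=-\partial_Xh^0$ is admissible by (P1).

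\medskip
{\it (ii) Density of states.} Let $P\in\triangle$, and let $h$ be a limit point of $h^N_P-h^N_{P_+}$. Both $P_+-P$ and $P-P_-$ lie in $\mathcal K$, so Lemma~\ref{window} gives $0\le h\le h^0_{X_-}=m$. In particular $|h-h^0_X|\le m$ has finite energy. Lemma~\ref{exchange} with $P'=(X,0)$ supplies the hypothesis of Lemma~\ref{char}, and so $h=h_P$. Thus
\begin{equation}\label{conv}
h^N_P-h^N_{P_+}\to h_P\qquad(P\in\triangle),
\end{equation}
and (ii) follows from Lemma~\ref{window}.

\medskip
{\it (iii) Wave field.} The functions $\Phi_N(P)=\max_SW_P(S)$ are convex and uniformly Lipschitz, and
\[
\Phi_N(P')\ge\Phi_N(P)-\int\beta_{P'-P}\,\rmd h^N_P-O(1/N).
\]
Subtract from $\Phi_N$ the affine function $\Phi_N(P_+)-\int\beta_{P-P_+}\,\rmd h^N_{P_+}$. By \eqref{conv}, any locally uniform limit of the result has the subgradient $(-\int b\,\rmd h_P,\ \int bs_0\,\rmd h_P)$ at every $P\in\triangle$. This is continuous in $P$ and is also the gradient of $\Phi$. Both functions vanish at $P_+$, so the limit equals $\Phi$ on $\triangle$.

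For KdV, $\ln\tau/2N^2$ is convex and differs from $\Phi_N$ by $O(1/N)$. After the same subtraction, its gradient therefore converges to $\nabla\Phi$ locally uniformly inside $\triangle$. Now use $u_N=2\partial_x^2\ln\tau$ and $3u_N^2+\partial_x^2u_N=-2\partial_x\partial_t\ln\tau$, noting that $\partial_x^2u_N=N^{-2}\partial_X^2u_N\to0$ in distributions.

For NLS, \eqref{mean} and Lemma~\ref{phase} show that, at fixed $T$, $\ln\tau/4N^2$ differs from $\Phi_N$ by a constant plus an error that is almost surely $O(1/N)$ in $L^1_\loc(\rmd X)$. Hence $|\psi_N|^2\to4\Phi_{XX}=4\int b\,\rmd f$.

\medskip
{\it (iv) Realisation of a given profile.} Let $|\rho|>0$ be the mass of $\rho$. Let $(\la_j,y_j)$, $j\le n=\lfloor|\rho|N\rfloor$, be the first terms of an i.i.d.\ sequence with law $\rho/|\rho|$. Since $m$ has no atoms, the $\la_j$ are distinct.

Form $S$ by keeping each point independently with probability $\rmd\nu_P/\rmd\rho$. The strong law for $U$-statistics with an integrable kernel \cite{Berk} gives $W_P(S)\to\Phi(P)$. So for almost every sample, $\liminf\Phi_N\ge\Phi$ at rational $P$, and hence at all $P$.

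Fix such a sample, whose empirical measures also converge to $\rho$. Any limit point $\nu$ of $N^{-1}\sum_{j\in S_P}\delta_{(\la_j,y_j)}$ satisfies $\nu\le\rho$. Truncating $g$ shows that $J_P(\nu)\ge\liminf\Phi_N(P)\ge\Phi(P)$. So $\nu$ is a maximiser and $h^N_P\to h_P$. By Lemma~\ref{window}, the hypothesis of the theorem holds on all intervals, with the profile $f^0$. \qed

\section{Summary and Outlook}\label{sec:outlook}

We have shown that the kinetic equation \eqref{kin} governs the Euler-scale evolution of KdV multi-solitons and of random-phase NLS multi-solitons at every attainable density. The attainable profiles are exactly those with $Gf\le b$. The evolution is given by the single variational formula \eqref{var}, which covers rarefied gases, dense gases and condensates.

Theorem~\ref{th2} also implies that two solutions of \eqref{kin} whose profiles agree on an interval agree in its triangle $\triangle$. Truncation therefore gives a global solution for any admissible data on the whole line, in particular for Riemann problems.

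Some assumption on the NLS phases is necessary. Suppose that all $\gamma_j=1$ at the origin. Then $\tau(0)=2^n\mathcal C(\{1,\dots,n\})$, and integrating $|\psi_N|^2=\partial_x^2\ln\tau$ gives $\int|x|\,|\psi_N(x,0)|^2\,\rmd x=2n\ln2$. The total mass $4\sum b_j$ is of order $n$. For $n$ of order $N$, the intensity thus concentrates at $X=0$, whereas the limit in Theorem~\ref{th2}(iii) is always bounded.

Our results require the spectrum to stay away from the real axis. They do not cover radiation, spectra accumulating at $\la=0$, or breather gases. They also give no rate of convergence and no information on the local statistics of the field. These remain natural problems for further work.

\end{document}
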